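\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Dubrovin type conjecture}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
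\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathbf i}\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\mathrm{ch}}\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Perf}{\mathrm{Perf}}\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\amb}{H^*_{\mathrm{amb}}(Y)}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{THE NON-SEMISIMPLE GAMMA CONJECTURE II FOR TORIC COMPLETE INTERSECTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dubrovin type conjecture of Sanda and Shamoto extends Gamma conjecture II to Fano manifolds whose quantum cohomology is not semisimple. We prove it on the ambient cohomology of every Fano complete intersection of nef divisors in a smooth projective toric variety. We prove it on the whole cohomology under a connectedness condition, which holds whenever the divisors are ample or the ambient variety is a product of projective spaces. Gamma conjecture II for quadrics and for Milnor hypersurfaces follows.

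The semiorthogonal decomposition comes from a toric minimal model program. We attach cycles in the mirror to its components, and these bound the growth of flat sections. A faithfulness theorem for the convolution algebra of the universal complete intersection carries the bounds over to the non-ambient classes.
\end{abstract}

\tableofcontents

\section{Introduction}

Gamma conjecture II of Galkin, Golyshev and Iritani \cite{GGI16} concerns a Fano manifold $Y$ with semisimple quantum cohomology. It predicts that the asymptotically exponential flat sections of the Dubrovin connection come from a full exceptional collection through the $\widehat\Gamma$-integral structure. It is known for Grassmannians \cite{GGI16}, toric Fano manifolds \cite{FZ19}, quadrics \cite{HK}, del Pezzo surfaces \cite{HKLSu} and Milnor hypersurfaces \cite{HKLSo}.

Hypersurfaces of higher degree are rarely semisimple, so one needs a more general statement to go beyond the theorem of Hu and Ke on quadrics. Sanda and Shamoto \cite{SS20} supplied one. The flat sections always have a Stokes decomposition, indexed by the eigenvalues of quantum multiplication by $c_1(Y)$. Their \emph{Dubrovin type conjecture} says that it is induced by a semiorthogonal decomposition of $\cD^b(Y)$; see Section \ref{sec:statement}. They proved this for complete intersections of index at least two in projective space.

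Let $X$ be a smooth projective toric variety, and let $L_1,\dots,L_c$ be nef line bundles such that $-K_X-\sum L_i$ is ample. Put $\cE=\bigoplus L_i$ and $\Lambda=H^0(X,\cE)$. By a \emph{Fano toric complete intersection} we mean the zero locus $Y$, of positive dimension, of a transverse section of $\cE$. Let $Z$ be the total space of $\cE^\vee$, and consider the condition
\begin{equation}\tag{$*$}
\text{the nonempty fibres of the natural map } Z\to\Lambda^\vee \text{ are connected.}
\end{equation}
It holds if the $L_i$ are ample, since they are then very ample. It also holds if $\cO(Z)$ is generated by $\Lambda$, for instance if $X$ is a product of projective spaces.

\begin{thm}[= Theorem \ref{main}]
Let $Y\subset X$ be a Fano toric complete intersection. For every $\tau\in H^2(X,\bC)$ and every admissible phase, the Dubrovin type conjecture holds on the ambient cohomology of $Y$. If $(*)$ holds, the conjecture holds on the whole of $H^*(Y)$.
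\end{thm}

There is no restriction on the index or the Hodge numbers. Thus the full conjecture holds for every Fano complete intersection in $\bP^n$, including those of index one. It also holds for every smooth divisor of bidegree $(d,e)$ in $\bP^n\times\bP^m$ with $d\le n$ and $e\le m$. Corollary \ref{cor} recovers Gamma conjecture II for the varieties of \cite{HK} and \cite{HKLSo}.

We outline the proof. Running a toric minimal model program on $Z$, and again on the centre of each of its steps, cuts $\cD^b(Z)$ into blocks. These induce a decomposition of $\cD^b(Y)$. In a tropical limit, each block corresponds to a critical value $v$ of the mirror potential $W$, possibly attained at infinity. We show that every compactly supported class of the block is mirror to a cycle in $\{\Re W>a\}$, for each $a<\Re v$. This bounds the growth of the ambient flat sections, together with all their derivatives in the equivariant parameters. The other flat sections are not computed by the mirror theorem. Under $(*)$, however, they are linear combinations of those derivatives. Comparing two opposite directions shows that all the bounds are sharp.

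Several ingredients are known. The decomposition of $\cD^b(Z)$ goes back to Kawamata \cite{Kaw06}, and we use the form given in \cite{BFK19,HL15}. Its relation to clusters of critical values appears in \cite{BDFKK,GW19}, and Iritani \cite{Iri20} matched it with Stokes structures for weak Fano toric blow-ups. Representing line bundles by sections in the mirror is a standard device; see \cite{Fan20}. Our period formula follows Iritani \cite{Iri09,Iri11}. The faithfulness argument is of the kind used in \cite{BrL06}. As in \cite{HK}, we check the conjecture at one convenient parameter and then deform.

Two limitations remain. Without $(*)$ we do not treat the non-ambient cohomology. Also, we work on $H^2(X)$, and do not study how the summands split further in the big quantum cohomology.

Section 2 contains the statement of the conjecture, and Section 3 a sufficient condition for it. Section 4 constructs the semiorthogonal decompositions and Section 5 the cycles. Section 6 proves the main theorem.

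\section{Preliminaries}

Throughout, $Y\subset X$ is a Fano toric complete intersection. Cohomology has complex coefficients and includes the odd part.

\subsection{Quantum cohomology and Dubrovin connection}

Write $c_1$ for $-K_X-\sum L_i$ and for its restriction $c_1(Y)$. For $\tau\in H^2(X)$, the quantum product $\bullet_\tau$ on $H^*(Y)$ is a polynomial in the monomials $q^\beta=e^{\tau\cdot\beta}$, where $\beta$ is effective on $X$. The Dubrovin connection is
\[
\nabla_D=\partial_D+z^{-1}D\bullet_\tau\quad(D\in H^2(X)),\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}c_1\bullet_\tau+\mu ,
\]
where $\mu=(\deg-\dim Y)/2$.

The universal zero locus $\cY\subset X\times\Lambda$ is a vector bundle over $X$. By Deligne's invariant cycle and semisimplicity theorems \cite{Del71}, the image $\amb$ of $H^*(X)$ is therefore the space of monodromy invariants of $\cY\to\Lambda$, and the Poincar\'e pairing is nondegenerate on it. In particular $\nabla$ preserves $\amb$. From now on, $V$ denotes either $\amb$ or $H^*(Y)$. An \emph{eigenvalue} means an eigenvalue of $c_1\bullet_\tau$ on $V$.

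\subsection{Flat sections around $z=\infty$}

Let $\cL(\tau,z)$ be the fundamental solution given by two-point descendants, as in \cite[Section 2.2]{HK}. For $\gamma\in H^*(Y)$ put
\[
\cZ(\gamma)=(2\pi)^{-\dim Y/2}\,\cL(\tau,z)\,z^{-\mu}z^{c_1}\,\widehat\Gamma_Y\,(2\pi\ii)^{\deg/2}\gamma .
\]
Then $E\mapsto\cZ(\ch E)$ is Iritani's $K$-group framing \cite{Iri09}, and $\cZ$ identifies $V$ with the space of $V$-valued flat sections. By homogeneity,
\begin{equation}\label{homog}
\cZ(\gamma)(\tau,z)=z^{-\mu}\cZ(\gamma)(\tau-c_1\log z,1).
\end{equation}
The pairing $[\gamma,\gamma')=\int_Y\cZ(\gamma)(\tau,e^{-\pi\ii}z)\,\cZ(\gamma')(\tau,z)$ is constant and extends the Euler form. The Poincar\'e complement $V'$ of $V$ is orthogonal to $V$ on both sides for this pairing.

Let $\cA\subset\cD^b(Y)$ be admissible, with projection kernel $P$. Let $H(\cA)\subset H^*(Y)$ be the image of $\gamma\mapsto p_{2*}\big(\ch(P)\,p_1^*(\gamma\,\mathrm{td}_Y)\big)$. This is a copy of the Hochschild homology of $\cA$. A semiorthogonal decomposition of $\cD^b(Y)$ gives in this way a direct sum decomposition of $H^*(Y)$, semiorthogonal for $[\cdot,\cdot)$; see \cite[Sections 4 and 5]{SS20}.

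\subsection{Flat sections around $z=0$}

For $\theta,a\in\bR$ put
\[
\cF^\theta_a=\Big\{\gamma\in V:\ \limsup_{z\to0,\ \arg z=\theta}|z|\log\|\cZ(\gamma)(\tau,z)\|\le-a\Big\}.
\]
A phase $\phi$ is \emph{admissible} if no nonzero difference of eigenvalues is parallel to $e^{\ii\phi}$. For such $\phi$ and an eigenvalue $u$, put $\theta_\pm=\phi\pm\pi/2$ and
\[
V^\phi_u=\cF^{\theta_+}_{\Re(ue^{-\ii\theta_+})}\cap\cF^{\theta_-}_{\Re(ue^{-\ii\theta_-})}.
\]
The following facts are standard.

\begin{lemma}\label{stokes}
\begin{enumerate}
\item[(1)] $\dim\cF^\theta_a$ is the number of eigenvalues with $\Re(ue^{-\ii\theta})\ge a$, counted with multiplicity. The subspace $\cF^\theta_a$ is locally constant in $(\tau,\theta,a)$ as long as no eigenvalue has $\Re(ue^{-\ii\theta})=a$.
\item[(2)] The left and right orthogonals of $\cF^\theta_a$ in $V$ are $\bigcup_{a'>-a}\cF^{\theta-\pi}_{a'}$ and $\bigcup_{a'>-a}\cF^{\theta+\pi}_{a'}$.
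\item[(3)] $V=\bigoplus_uV^\phi_u$, and $\cF^\theta_a=\bigoplus_{\Re(ue^{-\ii\theta})\ge a}V^\phi_u$ for $|\theta-\phi|\le\pi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the variable $1/|z|$ the system has asymptotically constant coefficients, so Perron's theorem gives the dimension. By Gronwall's inequality the upper limit above is continuous in $(\tau,\theta)$. This proves (1). A constant which decays is zero, so (2) follows by counting dimensions.

By (1), $\dim V_u^\phi$ is at least the multiplicity of $u$. Moreover, for $\gamma\in V^\phi_u$ the indicator function of $e^{u/z}\cZ(\gamma)$ is $\le0$ near $\theta_\pm$. By Phragm\'en--Lindel\"of it is $\le0$ on a sector of opening greater than $\pi$, so it vanishes there if $\gamma\neq0$. Hence the sum is direct, and (3) follows from (1).
\end{proof}

\subsection{Statement of the conjecture}\label{sec:statement}

\begin{conj}
Let $\phi$ be admissible at $\tau$. Order the distinct eigenvalues $u_1,\dots,u_m$ so that $\Im(e^{-\ii\phi}u_i)$ decreases. Then there is a semiorthogonal decomposition $\cD^b(Y)=\langle\cA_1,\dots,\cA_m\rangle$ with $V\cap H(\cA_i)=V^\phi_{u_i}$ for all $i$.
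\end{conj}

We call this the conjecture \emph{on} $V$. At $\tau=0$ the connection has exponential type \cite{Che24}, so the $V_u^\phi$ are its Hukuhara--Turrittin summands. The conjecture of \cite{SS20} is therefore the case $V=H^*(Y)$, $\tau=0$. See also \cite[Section 2.4]{Iri23}.

\section{A sufficient condition for the conjecture}

Call $(\tau,\theta)$ \emph{general} if the number of distinct eigenvalues is maximal at $\tau$, and the function $\Re(ue^{-\ii\theta})$ separates them.

\begin{thm}\label{criterion}
Let $\cD^b(Y)=\langle\cB_b\rangle_b$ be a semiorthogonal decomposition such that $V$ is the sum of the spaces $V_b=V\cap H(\cB_b)$. Suppose that, at one general $(\tau,\theta)$, every $\cF^\theta_a$ is a sum of some of the $V_b$. Then the conjecture holds on $V$ for all $\tau$ and all admissible $\phi$.
\end{thm}
\begin{proof}
Call an admissible subcategory $\cA$ \emph{split} if the projection to $V$ along $V'$ preserves $H(\cA)$. Each $\cB_b$ is split. Indeed, the projection of $H(\cB_b)$ is orthogonal, on the appropriate side, to each of the other $V_{b'}$, so it lies in $V_b$.

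Say that $(\tau,\theta)$ is \emph{realized} if there is a chain $0=\cD_0\subset\dots\subset\cD_m=\cD^b(Y)$ of split admissible subcategories such that the $V\cap H(\cD_i)$ are the steps of $\cF^\theta$. Any set of components of a semiorthogonal decomposition generates an admissible subcategory. So the given $(\tau,\theta)$ is realized.

Suppose that $(\tau,\theta)$ is realized and $\theta\pm\pi/2$ is admissible. By Lemma \ref{stokes}(2), the categories $\cD_i\cap{}^\perp\cD_{i-1}$ prove the conjecture for $\phi=\theta-\pi/2$. The categories $\cD_i\cap\cD_{i-1}^\perp$, in the reverse order, prove it for $\phi=\theta+\pi/2$. Conversely, by Lemma \ref{stokes}(3), the conjecture at $(\tau,\phi)$ implies that $(\tau,\theta')$ is realized for $|\theta'-\phi|\le\pi/2$. Iterating, we get the conjecture for all admissible phases at this $\tau$.

The set of $\tau$ with the maximal number of distinct eigenvalues is the complement of a proper analytic subset, so it is connected. Near a general pair the steps of the filtration are constant, so the conjecture propagates over this set. At any other pair, the filtration consists of some of the steps at a nearby general pair, and is realized by a subchain.
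\end{proof}

\section{Semiorthogonal decompositions}

This section constructs the decomposition to which we apply Theorem \ref{criterion}. The result is Proposition \ref{transfer}.

\subsection{Walls and centres}

A \emph{datum} consists of a finite set $A$, a saturated sublattice $M\subset\bZ^A$, and vectors $\omega\in\bR^A$ and $\zeta\in\bC^A$. Put $\vartheta=\Im\zeta$. We require
\begin{equation}\label{generic}
\lambda\cdot\omega\ne0\quad\text{and}\quad\lambda\cdot\vartheta\notin\pi\bQ\qquad\text{for all }0\ne\lambda\in M^\perp\cap\bQ^A .
\end{equation}
Let $\bT=(\bC^*)^A$ act on $\bC^A$, with coordinates $p_j$. Let $G\subset\bT$ be the subtorus with character group $\bZ^A/M$, and put $T=\bT/G$. For $\chi\in\bZ^A$ let $\cO(\chi)$ be the equivariant line bundle of which $p^\chi$ is a rational section, and let $e^\chi\in\bZ[\bZ^A]$ be its class. The \emph{null cone} is the common zero set of the nonconstant $G$-invariant monomials.

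For a \emph{time} $t\in\bR$ put
\begin{gather*}
\Sigma_t=\{I\subset A:\text{ some }l\in\omega+M_\bR\text{ has }l_j\ge t\text{ for all }j,\text{ with equality on }I\},\\
U_t=\{p\in\bC^A:\{j:p_j=0\}\in\Sigma_t\},\qquad\cX_t=[U_t/G].
\end{gather*}
A \emph{circuit} is a primitive vector $\lambda\in M^\perp\cap\bZ^A$ with minimal support $J$. Split $J=J_+\sqcup J_-$ by the sign of $\lambda_j$, and put $\eta_\pm=\sum_{J_\pm}|\lambda_j|$ and $\nu=\eta_+-\eta_-$.

We call $t_0$ a \emph{wall} if $\Sigma_{t_0}$ contains the support of a circuit, and \emph{regular} otherwise. At a wall $\lambda\cdot\omega=\nu t_0$. By \eqref{generic} we have $\nu\neq0$, and $\lambda$ is unique once we require $\nu>0$. There are finitely many walls, and $\Sigma_t$ is constant between them. From $\sum\lambda_j(l_j-t)=\nu(t_0-t)$ we get, for $t<t_0<t'$ close to $t_0$,
\[
U_t=U_{t_0}\setminus\{p_{J_+}=0\},\qquad U_{t'}=U_{t_0}\setminus\{p_{J_-}=0\}.
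\]

The mirror of the datum is the affine space $\bA=-R\omega+\zeta+M_\bC\subset\bC^A$, where $R$ is a large real number. Its coordinates are $w_j$. We write $x_j=e^{w_j}$, $\|x\|=\max|x_j|$ and $r_t=e^{-Rt}$.

At a wall, the projection $\bA_J$ of $\bA$ to $\bC^J$ is a hyperplane $\lambda\cdot w=\mathrm{const}$. The function $W_J=\sum_{j\in J}x_j$ on $\bA_J$ is critical exactly where $x_J=\sigma\lambda$ for some $\sigma$. These critical points are nondegenerate, and the critical value is $\nu\sigma$. Here $|\sigma|$ is a constant multiple of $r_{t_0}$. Writing $\alpha=\arg\sigma\in(-\pi,\pi)$, the critical points are the points $\xi_\chi$ with
\[
\Im w_j=\alpha+2\pi\chi_j\ \ (j\in J_+),\qquad\Im w_j=\alpha-\pi+2\pi\chi_j\ \ (j\in J_-),
\]
where $\chi\in\bZ^J$ satisfies
\begin{equation}\label{alpha}
\nu\alpha=\lambda\cdot\vartheta-\pi\eta_--2\pi\lambda\cdot\chi\in(-\pi\nu,\pi\nu).
\end{equation}

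The fibre of $\bA\to\bA_J$ over $\xi_\chi$ is the mirror $\bA_S$ of a new datum
\[
S=S_\chi=(A\setminus J,\ M\cap\bZ^{A\setminus J},\ \omega_S,\ \zeta_\chi),
\]
which we call a \emph{centre}. Here $\omega_S$ is the restriction of a point $l\in\omega+M_\bR$ with $l_j=t_0$ on $J$. A rational relation of $S$ extends uniquely to a relation of $A$ whose entries on $J$ sum to zero. This shows that $S$ satisfies \eqref{generic}. The complex $\Sigma^S_{t_0}$ is the link of $J$ in $\Sigma_{t_0}$, so $t_0$ is regular for $S$. The stacks $\cX^S_t$ do not depend on $\chi$.

\subsection{Blocks}

Let $t<t_0<t'$, where $t_0$ is the only wall in $[t,t']$. Define
\[
\Upsilon_\chi:\cD^b(\cX^S_{t_0})\to\cD^b(\cX_t),\qquad E\mapsto\cO_{\{p_{J_-}=0\}}(\chi)\otimes E .
\]
On equivariant classes this is multiplication by $K_\chi=e^\chi\prod_{j\in J_-}(1-e^{-\mathbf e_j})$, where the $\mathbf e_j$ are the unit vectors. Let $\cG\subset\cD^b(\cX_{t_0})$ consist of the complexes whose derived restriction to $\{p_J=0\}$ has all its $\lambda$-weights $k$ in the window
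\begin{equation}\label{window}
|2\pi k-\lambda\cdot\vartheta|<\pi\eta_- .
\end{equation}
Our convention is that $\cO(\chi)$ has weight $\lambda\cdot\chi$. The window consists of $\eta_-$ consecutive integers, starting at $k_1=\lceil(\lambda\cdot\vartheta-\pi\eta_-)/2\pi\rceil$. Condition \eqref{alpha} allows $\nu$ consecutive values $k_0,\dots,k_0+\nu-1$ of $\lambda\cdot\chi$, and $k_0\le k_1\le k_0+\nu$. The wall-crossing theorem of \cite{BFK19,HL15} reads as follows.

\begin{prop}\label{vgit}
Restriction gives an equivalence $\cG\cong\cD^b(\cX_{t'})$ and a full embedding $\cG\subset\cD^b(\cX_t)$. The functors $\Upsilon_\chi$ are fully faithful, and
\[
\cD^b(\cX_t)=\langle\cC_{k_0},\dots,\cC_{k_1-1},\ \cG,\ \cC_{k_1},\dots,\cC_{k_0+\nu-1}\rangle .
\]
Here $\cC_k$ is the orthogonal sum of the images of the $\Upsilon_\chi$ with $\lambda\cdot\chi=k$, where $\chi$ is taken modulo the projection of $M$ to $\bZ^J$. The assertions about $\cG$ also hold $\bT$-equivariantly.
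\end{prop}

The splitting of $\cC_k$ is the splitting by characters of $G\cap(\bC^*)^J$.

Starting at a regular time $t$, apply Proposition \ref{vgit} at every later wall. Then decompose each centre $S_\chi$ in the same way, starting at its time $t_0$. The process ends because $|A|$ decreases. We call the resulting components of $\cD^b(\cX_t)$ \emph{blocks}. The component $\cD^b(\cX_{t''})$, $t''\gg0$, is the \emph{last block}; it may be zero. Every other block is the last block of an iterated centre. The \emph{type} of a block is the sequence of circuits leading to it. The type determines the stack whose derived category is that block.

All the embeddings are $T$-equivariant and linear over the ring of $G$-invariants. So the blocks induce decompositions of the equivariant derived categories \cite{Ela12}. A complex is supported on the null cone exactly when the nonconstant invariant monomials act nilpotently on it. Hence the projections preserve this property, and the embeddings preserve and reflect it. For $\Upsilon_\chi$ we use here that an invariant monomial free of $p_{J_-}$ is also free of $p_{J_+}$.

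\subsection{Passage to the complete intersection}

Let $D_1,\dots,D_N$ be the toric divisors of $X$, and put $D_{N+i}=-L_i$. Take $A=\{1,\dots,N+c\}$ and $M=\{m:\sum m_jD_j=0\}$, with any $\omega,\zeta$ satisfying \eqref{generic}. Since $\sum_AD_j=c_1$ is ample and the $L_i$ are nef, $\cX_t=Z$ for $t\ll0$. The null cone cuts out the zero section $X$, because $\cE$ is globally generated.

Push-forward identifies $K_T(X)$ with the $K$-group of equivariant complexes on $Z$ supported on $X$. Each block $b$ of $\cD^b(Z)$ therefore gives a projector $P_b$ of $K_T(X)$. The torus $T$ acts on $\Lambda$ and $\cY$, and pull-back identifies $K_T(X)$ with $K_T(\cY)$.

\begin{prop}\label{transfer}
There is a $\Perf([\Lambda/T])$-linear semiorthogonal decomposition of $\cD^b([\cY/T])$, indexed by the blocks, whose projections act on $K_T(\cY)$ as the $P_b$. Let $\cD^b(Y)=\langle\cB_b\rangle$ be its base change to the fibre $Y$, and put $V_b=V\cap H(\cB_b)$. Then $V=\bigoplus V_b$, and $\dim V_b$ depends only on $A,M,\omega$ and the type of $b$.
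\end{prop}
\begin{proof}
We may assume $c\ge1$. Let $h:Z\times\Lambda\to\bC$ be the evaluation pairing, and put $Q=h^{-1}(0)$. Let $\widetilde T=T\times\bC^*$, where the second factor scales only the fibres of $Z$. We use the theorem of Isik and Shipman \cite{Isi13,Shi12} in its equivariant form \cite{Hir17}:
\[
\cD^b([\cY/T])\cong\cD^b([Q/\widetilde T])\big/\Perf([Q/\widetilde T]).
\]
This equivalence is linear over $[(X\times\Lambda)/T]$, and characters of $\bC^*$ act as even shifts. After a twist and a shift, $\cO_\cY$ corresponds to $\cO_{X\times\Lambda}$, since both come from the Koszul factorization of $h$.

The blocks give a decomposition of $\Perf([(Z\times\Lambda)/\widetilde T])$ which is stable under twisting by characters. It is therefore linear over $\Perf([(\bC\times\Lambda)/\widetilde T])$, where the map to $\bC$ is $h$. By base change \cite{Kuz11,Per19}, it induces decompositions of the perfect and the quasi-coherent complexes on $[Q/\widetilde T]$. Their projections commute with push-forward to $Z\times\Lambda$, so they preserve $\cD^b$ as well as $\Perf$. Hence the quotient inherits a semiorthogonal decomposition.

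Let $F$ be an equivariant complex on $X$. The $b$-component of $F\boxtimes\cO_\Lambda$ on $Q$ is supported on $X\times\Lambda$. By d\'evissage its class is that of $P_bF\boxtimes\cO_\Lambda$, once the characters of $\bC^*$ are set equal to $1$. This proves the first assertion. It also shows that the projectors of $H^*(Y)$ preserve $\amb$, so $V=\bigoplus V_b$.

The category $\cB_b$ is built from the block alone, with its $T$-action and its $\cO(Z)$-linear structure. These depend only on the type, and hence so does $\dim H(\cB_b)$. Now let $V=\amb$. For $F,F'\in K(X)$, the Euler pairing of their push-forwards to $Z$ and that of their restrictions to $Y$ are both equal to $\chi\big(F,F'\otimes\prod(1-L_i^{-1})\big)$. The Euler form is nondegenerate on $V_b$. So $\dim V_b$ is the rank of the Euler form on the objects of the block supported on the null cone, which again depends only on the type.
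\end{proof}

\section{Cycles attached to the blocks}

In this section we fix an arbitrary datum and put $n=\operatorname{rk}M$. The main result is Theorem \ref{cycles}. Statements about the mirror are for $R$ sufficiently large.

\subsection{Potentials and values}

A \emph{potential at time $t$} is a family $W=W_R$ of holomorphic functions on the polydisc $\{\|x\|\le r_t\}\subset\bC^A$ such that $\partial W/\partial x_j\to1$ uniformly as $R\to\infty$. The basic example is $\sum x_j$. We need the general case for an induction.

Let $S=S_\chi$ be a centre at a wall $t_0>t$. Choose a real linear splitting of $M_\bR\to\mathrm{pr}_JM_\bR$. It gives $\bA=\bA_J\times\bA_S$, with coordinates $(\xi,w')$. Put $x'=e^{w'}$ and $x''=(x_j)_{j\notin J}$. Then $x''_j=e^{\ell_j(\xi-\xi_\chi)}x'_j$ for real linear forms $\ell_j$.

Let $x'\in\bC^{A\setminus J}$ be any point with $\|x'\|/|\sigma|$ small. By the implicit function theorem, $\xi\mapsto W(e^\xi,x'')$ has a unique critical point $\xi(x')$ near $\xi_\chi$. Let $W_S(x')$ be the critical value. Then
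\begin{equation}\label{reduce}
|\xi(x')-\xi_\chi|+|\partial_jW_S(x')-1|=O(\|x'\|/|\sigma|)+o(1),\qquad W_S(0)=W(0)+\nu\sigma+o(\sigma).
\end{equation}
So $W_S$ is a potential for $S$ at every time $t'>t_0$.

Define the \emph{value} $v_b$ of a block recursively. The last block has value $W(0)$. A block coming from $S$ has its value with respect to $W_S$. In the second case, induction gives $v_b=W(0)+\nu\sigma+o(\sigma)$.

\subsection{Cycles and sections}

Choose $\delta>0$ small, so that $\eta_-(\frac\pi2+2\delta)<\eta_+(\frac\pi2-\delta)$ at all walls of the datum and of its iterated centres. Then choose $\varepsilon>0$ with $8|A|\varepsilon<\sin\delta$. Call $j$ \emph{relevant} at $x$ if $|x_j|\ge\varepsilon\|x\|$, and consider the open set
\[
\cP=\cP(\delta,\varepsilon)=\{x:\ |\arg x_j|<\tfrac\pi2-\delta\text{ for all relevant }j\}.
\]
With $c_0=\frac14\sin\delta$, every potential satisfies
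\begin{equation}\label{positive}
\Re W\ge\Re W(0)+2c_0\|x\|\quad\text{on }\cP .
\end{equation}

An inconsistent system of weak linear inequalities stays inconsistent when its constants are perturbed slightly. This has the following consequence.
\begin{equation}\label{farkas}
\parbox{0.84\textwidth}{Fix a closed interval of times, possibly unbounded. For large $R$, if $w\in\bA$ and $\|x\|=r_t$ with $t$ in the interval, then the set of relevant indices belongs to $\Sigma_{\tilde t}$ for some $\tilde t$ in the interval.}
\end{equation}

We produce cycles as follows. Let $B$ be locally compact, and let $\cV\subset B\times\bR^n$ be open. Suppose that each fibre of $\mathrm{pr}:\cV\to B$ is a disjoint union of convex open sets. Then $R^i\mathrm{pr}_!\bZ=0$ for $i\ne n$, so
\begin{equation}\label{sections}
H^n_c(\cV)=\Gamma_c(B,R^n\mathrm{pr}_!\bZ).
\end{equation}
The stalks of this sheaf are freely generated by the components of the fibres. We call the right-hand side the \emph{section} of a class. When $B$ is an oriented $n$-manifold with boundary, $H^n_c(\cV)=H_n(\cV,\partial\cV)$, and we speak of the section of a relative cycle.

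We apply this to the map $w\mapsto\Re w$. If the condition $x\in\cP$ is imposed over a point with relevant set $I$, the components of the fibre are the nonempty sets among
\[
\{|\Im w_j-2\pi\chi_j|<\tfrac\pi2-\delta\text{ for }j\in I\},\qquad\chi\in\bZ^I.
\]
If no condition is imposed we take $I=\emptyset$. All these sets are nonempty when $I$ contains no circuit.

For $f\in\bZ[\bZ^A]$, let $f|_I$ be its image in $\bZ[\bZ^I]$. The $f|_I$ form a section, provided the exponents of $f$ label nonempty sets. If $f$ is the class of an equivariant complex on $U_t$ and $I\in\Sigma_t$, then $f|_I$ is its class on the orbit $\{p_j=0\Leftrightarrow j\in I\}$. Suppose the complex is supported on the null cone. Then $f|_I\neq0$ implies that no nonzero $m\in M_\bR$ with $m\ge0$ vanishes on $I$. So the region where $\|x\|$ is bounded above, and the $|x_j|$ with $j\in I$ are bounded below, is bounded in $\Re w$. The section therefore has compact support.

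For such $f$ and a regular time $t$, we obtain a class
\[
[f]_t\in H^n_c(\cU_t),\qquad\cU_t=\{w\in\bA:\ \|x\|\le r_t,\text{ and }x\in\cP\text{ if }\|x\|=r_t\}.
\]
Let $a<\Re W(0)+c_0r_t$. We say that $f$ \emph{lies above $a$ at time $t$} if $[f]_t$ is represented by a relative cycle in $\{\Re W>a\}$. Equivalently, $[f]_t$ restricts to zero on the closed subset $\{\|x\|<r_t,\ \Re W\le a\}$ of $\cU_t$. The second form shows that the notion is unchanged if we replace $\cP$ by the smaller set $\cP'=\cP(2\delta,\varepsilon/2)$.

\begin{thm}\label{cycles}
Let $W$ be a potential at a regular time $t$. Let $f$ be the class of an equivariant complex which belongs to a block $b$ of $\cD^b(\cX_t)$ and is supported on the null cone. For large $R$, the class $f$ lies above every $a<\Re v_b$ at time $t$.
\end{thm}

We first show that this property passes through the embedding of $\cG$.

\begin{lemma}\label{shell}
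Let $t<t'$ be regular times with at most one wall $t_0$ between them. Let $f$ be the class of an equivariant complex on $U_{t_0}$, or on $U_t$ if there is no wall, supported on the null cone. If there is a wall, assume that $\lambda\cdot\chi$ lies in the window \eqref{window} for every exponent $\chi$ of $f$. If $W$ is a potential at time $t$ and $f$ lies above $a$ at time $t'$, then $f$ lies above $a$ at time $t$.
\end{lemma}
\begin{proof}
Let $\cV=\{\|x\|\le r_t,\text{ and }x\in\cP\text{ if }\|x\|\ge r_{t'}\}$. By \eqref{farkas}, the only circuit that a relevant set can contain is $J$. In that case the set labelled by $\chi$ is nonempty if
\[
|2\pi\lambda\cdot\chi-\lambda\cdot\vartheta|<(\eta_++\eta_-)(\tfrac\pi2-\delta).
\]
This follows from \eqref{window} and the choice of $\delta$. So $f$ defines a class in $H^n_c(\cV)$. It maps to $[f]_t$, and it restricts to $[f]_{t'}$ on $\cU_{t'}$. By \eqref{positive}, $\cV\cap\{\Re W\le a\}$ lies in $\cU_{t'}$. Hence the class comes from $\cV\cap\{\Re W>a\}$.
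\end{proof}

By \eqref{farkas}, the lower bound on $R$ is uniform as $t'\to+\infty$ after the last wall. For $W=\sum x_j$ it is also uniform as $t\to-\infty$ before the first wall.

\subsection{The cycle of a circuit}

Fix a wall and a critical point $\xi_\chi$, and put $d=|J|-1$. In this subsection we rescale $x_J$ so that $|\sigma|=1$. Then nothing depends on $R$.

\begin{lemma}\label{circuit}
There is $r_0$ such that, for every $r>r_0$, there is a compact relative $d$-cycle $C$ in $\bA_J\cap\{\|x\|\le r\}$ with the following properties. The disc and the constants are independent of $r$.
\begin{enumerate}
\item[(i)] Near $\xi_\chi$, the cycle $C$ is a smooth disc on which $\Re W_J$ has a nondegenerate minimum at $\xi_\chi$.
\item[(ii)] For each $\rho>0$ there is $c(\rho)>0$ such that $\Re(W_J-\nu\sigma)\ge c(\rho)\max(1,\|x\|)$ on $C$ outside the $\rho$-ball around $\xi_\chi$.
\item[(iii)] Over $\|x\|\ge r_0$, the cycle $C$ lies in $\cP$ and has section $K_\chi$. Its degree over $\Re\bA_J$ is $K_\chi|_\emptyset$.
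\item[(iv)] $\Re w=O(\log r)$ on $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $d=0$, take the point $\xi_\chi$. Let $d>0$, and translate so that $\chi=0$. Since $\nu>0$, not all of $J$ is relevant when $\|x\|\ge r_1$, for a large $r_1$. The section $K_0$ vanishes wherever some $j\in J_-$ is not relevant. So \eqref{sections} gives a relative cycle with section $K_0$ in
\[
\cP\cap\{r_1\le\|x\|\le r,\ \ |x_j|>\varepsilon\|x\|/2\text{ for }j\in J_-\}.
\]
It satisfies (ii) by \eqref{positive}, and (iv) because $\lambda\cdot\Re w$ is constant. Its inner boundary gives a class $\partial\in H_{d-1}(\cP\cap\{\|x\|=r_1\})$, and we may fix its representative independently of $r$. It remains to show that $\pm\partial$ is homologous, in $\{\Re(W_J-\nu\sigma)>0\}$, to the boundary of a small disc as in (i). Adding the homology and the disc then gives $C$.

\emph{Step 1: the case $\alpha=0$.} Let $\mathcal H$ be the contour consisting of the segment $1+\ii[-h,h]$ and two rays leaving its ends in the directions $\pm(\frac\pi2+2\delta)$. Consider the cycle
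\begin{equation}\label{hankel}
x_j=\lambda_jy_j\ \ (j\in J_-),\qquad x_j=\lambda_je^{s_j}\,y\ \ (j\in J_+),\qquad y=\prod_{i\in J_-}y_i^{a_i},
\end{equation}
where $a_i=|\lambda_i|/\eta_+$, $y_i\in\mathcal H$, $s_j\in\bR$ and $\sum_{J_+}\lambda_js_j=0$. We have $|\arg y|<\frac\pi2-\delta$. Also $\sum\lambda_je^{s_j}\ge\eta_+$, with a nondegenerate minimum at $s=0$.

Suppose all $y_i$ lie on the segment, with arguments $\varphi_i$. Since $\log\cos$ is strictly concave and $\sum a_i<1$,
\[
\Re y=\cos\Big(\sum a_i\varphi_i\Big)\Big/\prod(\cos\varphi_i)^{a_i}\ge1 .
\]
Equality holds only at $\varphi=0$, and this minimum is nondegenerate. If some $y_i$ lies on a ray, then $\Re y\ge|y|\sin\delta>1$, provided $h$ is large. As $\Re y_i\le1$, it follows that $\Re W_J$ has a unique and nondegenerate minimum $\nu$ on the cycle, at $\xi_0$.

The function $\|x\|$ is proper on the cycle, and the cycle lies in $\cP$ where $\|x\|$ is large. For $j\in J_-$, the two ends of $\mathcal H$ lie in the components $\chi_j=0$ and $\chi_j=-1$, with opposite orientations. So the section is $\pm K_0$. This proves the claim for $\alpha=0$.

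\emph{Step 2: general $\alpha\in(-\pi,\pi)$.} Multiply $x$ by $e^{-\ii\alpha}$. We are then in the space of Step 1. The set $\cP$ is replaced by $e^{-\ii\alpha}\cP$, and $\partial$ by a class $\partial_\alpha$. Put
\[
O=\{(w,u):\ W_J(w)=\nu e^u,\ \Re u>0\}.
\]
We claim that $u$ makes $O$ a fibre bundle over the right half-plane. Suppose $|d\log W_J|\to0$ along a sequence, in the flat metric of $\bA_J$. Then $x=\sigma'(\lambda+o(1))$ for some scalars $\sigma'$. The equation of $\bA_J$ forces $|\sigma'|\to1$, so $\Re u\to0$. Thus $|du|$ is bounded below over compact subsets of the half-plane. Horizontal lifts are therefore complete, and the claim follows.

Lift $\partial_\alpha$ to $O$ using the branch $|\Im u+\alpha|<\pi$. A compact representative for one $\alpha$ also serves for nearby $\alpha$. So the class of $\partial_\alpha$ in $H_{d-1}(O)$ is independent of $\alpha$.

Choose Morse coordinates in which $W_J-\nu$ is a sum of squares. The small spheres in $e^{-\ii\alpha/4}\bR^d$ lift to $O$ near $u=0$, and they are all homotopic there. By Step 1 they are homologous to $\pm\partial_\alpha$. The sphere for a given $\alpha$ bounds a disc as in (i). Both it and $\partial_\alpha$ lie over the region
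\[
\{|W_J|>\nu,\ \Re\big(e^{\ii\alpha}(W_J-\nu)\big)>0\},
\]
lifted by the branch above. This region is contractible, so its preimage is homotopy equivalent to $O$. The two cycles are therefore homologous in that preimage.
\end{proof}

\subsection{Proof of Theorem \ref{cycles}}

We use induction on $|A|$, and normalize $W(0)=0$.

Suppose the complex comes from $\cG$ at the next wall. The terms of $K_0$ of highest and lowest $\lambda$-weight are single monomials. By division, the class on $U_{t'}$ is represented by some $f$ with weights in \eqref{window}. By Proposition \ref{vgit}, $f$ also represents the lift to $\cG$. So Lemma \ref{shell} lets us pass to the later time $t'$, and two cases remain.

In the first case $b$ is the last block and there is no later wall. Then $a<0$, so $\Re W>a$ on all of $\cU_{t'}$ for $t'\gg0$. Lemma \ref{shell} finishes the proof.

In the second case $b$ comes from a centre $S=S_\chi$ at the next wall $t_0$. Split the complex by characters of $(\bC^*)^J$. Twisting by $m\in M$ translates cycles by $2\pi\ii m$ and preserves $W$. So we may assume $f=K_\chi g$, where $g$ is the class of an equivariant complex in a block of $S$, supported on its null cone. By Lemma \ref{shell} we may take $t$ close to $t_0$. Fix $t'>t_0$ close to $t_0$. By induction, $g$ lies above $a$ for $W_S$ at time $t'$.

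We choose a small $\rho>0$, then a much smaller $\rho'>0$, and then $R$. Let $C$ be the cycle of Lemma \ref{circuit} in $\{\|x_J\|\le r_t\}$.

\emph{Step 1: a class in the directions of the centre.} Let $C^+$ be a small compact neighbourhood of $C$, and put
\[
\cV=\{(\xi,w'):\ \xi\in C^+,\ \|x''\|\le r_t,\text{ and }x''\in\cP\text{ if }\|x''\|\ge2r_{t'}\}.
\]
Project $\cV$ to $(\xi,\Re w')$. By Lemma \ref{circuit}(iv), $\Re(\xi-\xi_\chi)/R=O(t_0-t)$ on $C^+$. As in \eqref{farkas}, the relevant sets of $x''$ that occur belong to $\Sigma^S_{t_0}$. So $g$ defines a class $\gamma\in H_c^{n-d}(\cV)$.

We claim that $\gamma$ can be supported away from the closed set
\[
\Omega=\{|\xi-\xi_\chi|\le\rho,\ \ \|x'\|\le\rho'|\sigma|,\ \ \Re W_S(x')\le a\}.
\]
Indeed, $g$ defines a class on the subset $\{\|x'\|\le2r_t,\text{ and }x'\in\cP'\text{ if }\|x'\|\ge r_{t'}\}$ of $\bA_S$. By \eqref{reduce}, the bound \eqref{positive} holds for $W_S$ on $\|x'\|\le\rho'|\sigma|$. As in Lemma \ref{shell}, this class can be supported away from $\{\|x'\|\le\rho'|\sigma|,\ \Re W_S\le a\}$. Pull it back to the part of $\cV$ over $|\xi-\xi_\chi|\le\rho$. This is possible because there $x'\in\cP'$ implies $x''\in\cP$. The pull-back has section $g$, so it is the restriction of $\gamma$ by \eqref{sections}. Hence $\gamma$ restricts to zero on $\Omega\cap\cV$, which proves the claim.

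\emph{Step 2: the product.} Take the cup product of $\gamma$ with the class dual to $C$. It has degree $n$, and it is supported on a compact set $K\subset\cV\setminus\Omega$ on which $\xi\in C$.

Consider a point of $K$ with $\|x\|=r_t$, and a relevant index $j$. If $j\in J$, then $j$ is relevant for $x_J$ and $\|x_J\|\ge r_0|\sigma|$. If $j\notin J$, then $j$ is relevant for $x''$ and $\|x''\|\ge2r_{t'}$. In both cases $|\arg x_j|<\frac\pi2-\delta$. So $K\subset\cU_t$. The section of the product is the product of the sections, namely $K_\chi g$. Thus the product is $\pm[f]_t$.

\emph{Step 3: passing through the exact critical points.} Take a cut-off function $\beta$ of $|\xi-\xi_\chi|/\rho$ and $\|x'\|/(\rho'|\sigma|)$. Let it equal $1$ when both are at most $1$, and $0$ when either is at least $2$. Apply the map
\[
(\xi,w')\mapsto\big(\xi+\beta\cdot(\xi(x')-\xi_\chi),\,w'\big).
\]
It moves points by $O(\rho')$, and only where $\|x\|=O(\sigma)$. So it does not change the class.

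We check that $\Re W>a$ on the image of $K$. Recall that $a<\Re(\nu\sigma)+o(\sigma)$ and $W=\sum x_j+o(\|x\|)$. On $K$ we also have $\Re\sum x''_j\ge2c_0\|x''\|-o(\sigma)$. There are three cases.
\begin{itemize}
\item Let $|\xi-\xi_\chi|\ge\rho$. By Lemma \ref{circuit}(ii), $\Re(W-\nu\sigma)\ge\frac12c(\rho)|\sigma|$ before the move. The move changes $W$ by $O(\rho'\sigma)$, which is much smaller.
\item Let $|\xi-\xi_\chi|\le\rho$ and $\|x'\|\ge\rho'|\sigma|$. By Lemma \ref{circuit}(i) and completion of the square, $\Re(W_J-\nu\sigma)\ge-O(\rho'^2)|\sigma|$ after the move. Moreover $\Re\sum x_j''\ge c_0\|x'\|\ge c_0\rho'|\sigma|$, and this term dominates.
\item Let $|\xi-\xi_\chi|\le\rho$ and $\|x'\|\le\rho'|\sigma|$. For fixed $x'$, the disc of $C$ has been translated so that its centre is $\xi(x')$. On it $\Re W$ is critical at the centre, and is still strictly convex in the coordinates of the disc. So $\Re W\ge\Re W_S(x')$. This exceeds $a$ because $K\cap\Omega=\emptyset$.
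\end{itemize}
The choices of $\rho$, $\rho'$ and $R$ did not depend on $a$. This proves the theorem. \qed

\section{Proof of the conjecture for toric complete intersections}

We now prove the main theorem.

\begin{thm}\label{main}
For every $\tau\in H^2(X)$ and every admissible $\phi$, the Dubrovin type conjecture holds on $\amb$. If $(*)$ holds, it holds on $H^*(Y)$.
\end{thm}

We use the datum of Section 4.3 and the potential $W=\sum_{j\in A}x_j$.

\subsection{The $I$-function and periods}

Lift the $D_j$, $j\in A$, to $H^2_T(X)$ by restricting the toric divisors of $Z$. This also lifts the $L_i$ and $c_1$. For $m\in M_\bC$, the class $\langle m\rangle=\sum m_jD_j$ lies in $H^2_T(\mathrm{pt})$. We complete $H^*_T(\mathrm{pt})$ at its augmentation ideal $\mathfrak m$, and all formulas below are formal series in the equivariant parameters. Put
\[
(\gamma,\gamma')=\int_X\gamma\gamma'\prod L_i,\qquad
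\widehat\Gamma=\frac{\prod_{j\le N}\Gamma(1+D_j)}{\prod_i\Gamma(1+L_i)},\qquad
\Ch=(2\pi\ii)^{\deg/2}\ch .
\]
Let $\cL^{tw}$ be the fundamental solution of the equivariant theory of $X$ twisted by the Euler class of $\cE$. Its non-equivariant limit restricts to $\cL$ on $\amb$ \cite{KKP03}. Givental's mirror theorem \cite{Giv98} gives $\cL^{tw}(\tau,z)^{-1}1=e^{-\kappa/z}I(\tau,z)$, where
\[
I(\tau,z)=e^{\tau/z}\sum_\beta q^\beta\prod_{j\le N}\frac{\prod_{k\le0}(D_j+kz)}{\prod_{k\le D_j\cdot\beta}(D_j+kz)}\prod_i\prod_{k=1}^{L_i\cdot\beta}(L_i+kz).
\]
Here $\kappa=\kappa(\tau)$ is a linear combination of the $q^\beta$ with $c_1\cdot\beta=1$.

For $\zeta'\in\bC^A$ put $\tau(\zeta')=\sum_A\zeta'_jD_j-\pi\ii\sum L_i$. Let $F\in K_T(X)$, and let $f$ be the class of its push-forward to $Z$. On $\zeta'+M_\bC$, the relevant sets for large $\|x\|$ are cones of the fan of $Z$. So $f$ defines a relative cycle in $\{\|x\|\le r\}$ for all large $r$.

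By Hardt's theorem, the part of $\cP$ in the torus $\exp(\zeta'+M_\bC)$ is semialgebraically trivial over large values of $\|x\|$. Hence the relative cycle extends to a cycle $\Gamma_f$ with a semialgebraic tail in $\cP$, on which $\|x\|$ is proper. Along the tail, the volume and $|w|$ grow at most polynomially in $\|x\|$. By \eqref{positive}, integrals over $\Gamma_f$ of $e^{-W}$ times a polynomial in $x$ and $w$ converge. By Stokes' theorem they depend only on $f$. Translating $\Gamma_f$ inside $\cP(\delta/2,2\varepsilon)$ shows that they are holomorphic in $\zeta'$.

\begin{lemma}\label{period}
With a sign independent of $F$ and $\zeta'$,
\[
\big(\widehat\Gamma\,\Ch F,\ I(\tau(\zeta'),-1)\big)=\pm\frac1{(2\pi\ii)^c}\int_{\Gamma_f}e^{-W+\langle w-\zeta'\rangle}\,x_{N+1}\cdots x_{N+c}\,dw .
\]
\end{lemma}
\begin{proof}
On both sides, twisting $F$ by $\cO(\chi)$ amounts to replacing $\zeta'$ by $\zeta'-2\pi\ii\chi$. Line bundles span $K_T(X)$, and both sides are holomorphic. So we may assume that $F=\cO_X$ and that $\tau=\tau(\zeta')$ is real.

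Let $I_X$ be the $I$-function of the toric Fano manifold $X$. Iritani \cite[Section 4]{Iri09} proved that, for real $\tau$,
\[
\Pi(\tau):=\int_X\widehat\Gamma_X\,I_X(\tau,-1)=\int\exp\Big(-\sum_{j\le N}x_j+\sum_{j\le N}w_jD_j-\tau\Big)dw .
\]
The last integral is over the real $w$ for which $\sum_{j\le N}w_jD_j=\tau$ non-equivariantly. Hankel's formula gives
\[
\frac{L}{\Gamma(1+L)}\prod_{k=1}^m(L-k)=\frac1{\Gamma(L-m)}=\frac1{2\pi\ii}\int_{\mathcal H}e^yy^{m-L}dy .
\]
So the left-hand side of the lemma is
\[
(2\pi\ii)^{-c}\int_{\mathcal H^c}e^{\sum y_i}\,\Pi\Big(\tau+\sum L_i\log y_i\Big)dy .
\]
Termwise integration is allowed because the $\beta$-term of $I_X$ is $O\big(C^{|\beta|}/(-K_X\cdot\beta)!\big)$ and $c_1$ is ample.

We can write $L_i=\sum_{j\le N}a_{ij}D_j$ non-equivariantly, with rational $a_{ij}\ge0$ and $\sum_ia_{ij}<1$. Indeed, the origin of the anticanonical polytope is a sum of points of the polytopes of the $L_i$ and an interior point of the polytope of $c_1$. We take $\delta$ so small that $(\frac\pi2+2\delta)\sum_ia_{ij}<\frac\pi2-\delta$.

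Iritani's formula continues analytically when each $x_j$ is multiplied by a number with positive real part. So our expression is the required integral over the cycle
\[
x_{N+i}=-y_i,\qquad x_j=x_j^0\prod_iy_i^{a_{ij}},
\]
where $y\in\mathcal H^c$ and $x^0$ runs over Iritani's positive cycle. As for \eqref{hankel}, this cycle has its tail in $\cP$, and its section is $\pm\prod_i(1-e^{-\mathbf e_{N+i}})=\pm f$.
\end{proof}

From now on $\tau=\tau(-R\omega+\zeta)$. We say that a function $\psi$ of $z>0$ \emph{has rate} $a$ if $\limsup_{z\to0}z\log|\psi|\le-a$.

\begin{lemma}\label{growth}
Fix $F\in K_T(X)$ and a block $b$. For large $R$ and every $\gamma\in H^*_T(X)$, each coefficient of the series
\[
\big(\cL^{tw}(\tau-c_1\log z,1)\,\widehat\Gamma\,\Ch(P_bF),\ \gamma\big)
\]
has rate $\Re(v_b-\kappa)$.
\end{lemma}
\begin{proof}
Let $f$ be the class of $P_bF$ on $Z$, and take $\gamma=1$ first. We use the unitarity of $\cL^{tw}$, the mirror theorem and Lemma \ref{period}, and rescale $x$ by $z$. The series becomes a constant multiple of
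\[
z^{-c}e^{\kappa/z}\int_{\Gamma_f}e^{-W/z+\langle w+R\omega-\zeta\rangle}x_{N+1}\cdots x_{N+c}\,dw .
\]
By Theorem \ref{cycles} and Lemma \ref{shell}, we can take $\Gamma_f\subset\{\Re W>a\}$ for any $a<\Re v_b$. This gives the rate. Derivatives in $\tau$ insert only polynomial factors, so they have the same rate.

The ring $H^*_T(X)$ is generated by divisors, and the $q^\beta$ with $\beta\neq0$ have positive degree. By the quantum differential equation and induction on degree, the pairing with any $\gamma$ is obtained from the pairing with $1$ by a differential operator whose coefficients are polynomial in $q$ and the equivariant parameters.
\end{proof}

\subsection{The convolution algebra}

Let $\cK$ be the derived push-forward of the constant sheaf along the proper map $\cY\to\Lambda$. Consider the convolution algebra \cite[Section 8.6]{CG97}
\[
\mathfrak A=\Ext^*_T(\cK,\cK)\cong H^{T,BM}_*(\cY\times_\Lambda\cY).
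\]
It is a finitely generated $H^*_T(\mathrm{pt})$-module. It acts on $H^*_T(\cY)=H^*_T(X)$. It also acts, through $\mathfrak A/\mathfrak m\mathfrak A$, on the stalk $H^*(Y)$.

\begin{lemma}\label{faithful}
If $(*)$ holds, then $\mathfrak A$ acts faithfully on $H^*_T(\cY)$.
\end{lem ma}
\begin{proof}
The subbundles $\cY\subset X\times\Lambda$ and $Z\subset X\times\Lambda^\vee$ are annihilators of each other. Let $\pi:Z\to\Lambda^\vee$ be the projection. The Fourier--Sato transform \cite[Section 3.7]{KS90} is an equivalence which takes $\cK$ to a shift of $\cK'=R\pi_*\bC_Z$. It identifies the stalk $H^*_T(\cY)$ of $\cK$ at $0$ with the costalk $H^*_{T,X}(Z)$ of $\cK'$ at $0$.

By $(*)$, the image $\pi(Z)$ is equivariantly homeomorphic to the affine toric variety $\operatorname{Spec}\cO(Z)$. Let $i:O\to\pi(Z)$ be an orbit. Its stabilizer $T_O$ is a torus. Over the smallest invariant open neighbourhood of $O$, the variety $Z$ is a product $O\times Z'$. Here $Z'$ is a smooth toric variety for $T_O$, projective over an affine toric variety with a fixed point. Let $Z'_0$ be the fibre over that point. Both $Z'$ and $Z'_0$ are paved by Bia{\l}ynicki-Birula cells. We draw two conclusions.
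\begin{enumerate}
\item[(a)] $H^*_T(i^*\cK')=H^*_{T_O}(Z')$ is free over $H^*_{T_O}(\mathrm{pt})$. It is generated by toric divisors, so it is a quotient of $H^*_T(Z)$.
\item[(b)] $H^*_T(i^!\cK')=H_*^{T_O,BM}(Z'_0)$ is also free. By localization it embeds in $H^*_T(i^*\cK')$, with torsion cokernel.
\end{enumerate}

Suppose that a nonzero homogeneous element $e$ acts trivially on $H^*_T(\cY)$. By (a) and (b) for $O=\{0\}$, it acts trivially on $H^*_T(Z)$. By (a), it then acts trivially on every $H^*_T(i^*\cK')$.

Exhaust $\pi(Z)$ by invariant open sets, adding one orbit at a time. Let $O$ be the first orbit after whose addition the restriction of $e$ is nonzero. That restriction is induced by a nonzero morphism $e':i^*\cK'\to i^!\cK'[k]$. By \cite[Section 12]{BL94}, equivariant complexes on $O$ are dg modules over $H^*_{T_O}(\mathrm{pt})$. The two modules here are free, so $e'$ is nonzero on cohomology. By (b), $i^*e$ is then nonzero on cohomology, a contradiction.
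\end{proof}

\begin{prop}\label{inclusion}
Suppose that $V=\amb$, or that $V=H^*(Y)$ and $(*)$ holds. For large $R$ we have $V_b\subset\cF^0_{\Re(v_b-\kappa)}$ for every block $b$.
\end{prop}
\begin{proof}
For $V=\amb$, the space $V_b$ is spanned by the classes $\ch(P_bF)|_Y$. The assertion then follows from \eqref{homog} and the constant terms in Lemma \ref{growth}.

Now assume $(*)$. Let $\widehat{\mathfrak A}$ be the $\mathfrak m$-adic completion of $\mathfrak A$. We exhibit three operators as elements of it.

First, cup product with $\widehat\Gamma$ lies in $\widehat{\mathfrak A}$, and it acts on $H^*(Y)$ as $\widehat\Gamma_Y$.

Second, the projection of $\cD^b([\cY/T])$ onto its $b$-component is linear over $[\Lambda/T]$. So it has an equivariant kernel on the derived fibre product $\cY\times_\Lambda\cY$ \cite{BZNP}. Push this kernel to $\cY\times\cY$, take its Chern character with supports, and multiply by the Todd class of the source. Conjugating by $(2\pi\ii)^{\deg/2}$ gives an element $e_b\in\widehat{\mathfrak A}$. By Grothendieck--Riemann--Roch and Proposition \ref{transfer},
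\[
e_b\,\Ch F=\Ch(P_bF),\qquad e_b\,H^*(Y)=(2\pi\ii)^{\deg/2}H(\cB_b).
\]

Third, every stable map to $\cY$ lands in a fibre over $\Lambda$. So the equivariant two-point descendant classes of $\cY$ push forward to elements of $\mathfrak A$. They make the fundamental solution of $\cY$ a series $\cL^\cY$ in the $q^\beta$, with coefficients in $\widehat{\mathfrak A}$. It acts on $H^*(Y)$ as $\cL$, by base change for virtual classes. It acts on $H^*_T(X)$ as $\cL^{tw}$, by \cite{KKP03} applied to the zero locus $\cY\subset X\times\Lambda$.

Choose finitely many $F_k$ whose classes $\Ch F_k$ generate the completion of $H^*_T(X)$, and let $\{\gamma_l\}$ be a basis of $H^*_T(X)$. The equivariant class $\prod L_i$ is not a zero divisor. By Lemma \ref{faithful}, the map $e\mapsto\big((e\,\Ch F_k,\gamma_l)\big)_{k,l}$ is therefore injective on $\widehat{\mathfrak A}$. By the Artin--Rees lemma, if the image of $e$ vanishes modulo a fixed high power of $\mathfrak m$, then $e\in\mathfrak m\widehat{\mathfrak A}$.

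Hence each matrix entry of $e$ on $H^*(Y)$ is a fixed linear combination of finitely many coefficients of the series $(e\,\Ch F_k,\gamma_l)$. Apply this, term by term in $q$, to $\cL^\cY(\tau-c_1\log z,1)\,\widehat\Gamma\,e_b$. Lemma \ref{growth} and \eqref{homog} give the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Replace $\zeta$ by $\zeta+\pi\ii\one$, where $\one=(1,\dots,1)$. This preserves \eqref{generic} and replaces $\tau$ by $\tau+\pi\ii c_1$. By \eqref{homog}, it amounts to looking in the direction $\theta=-\pi$.

On the mirror, the change is $x\mapsto-x$. The centres at a wall are the connected components of $\{x\in\exp\bA:\ x_J\in\bC\lambda\}$. So the new blocks are in bijection with the old ones. This bijection $b\mapsto b'$ preserves types, and $v_{b'}=-v_b$. The constant $\kappa$ changes sign as well. Proposition \ref{inclusion}, applied to both data, gives
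\[
\bigoplus_{\Re(v_b-\kappa)\ge a}V_b\subset\cF^0_a,\qquad
\bigoplus_{\Re(v_b-\kappa)<a}V_{b'}\subset\bigcup_{a'>-a}\cF^{-\pi}_{a'} .
\]
By Proposition \ref{transfer}, $\dim V_{b'}=\dim V_b$, so the dimensions of the two direct sums add up to $\dim V$. By Lemma \ref{stokes}, so do those of the two spaces containing them. Therefore
\begin{equation}\label{equal}
\cF^0_a=\bigoplus_{\Re(v_b-\kappa)\ge a}V_b\qquad\text{for all }a .
\end{equation}

It remains to make $(\tau,0)$ general. The number of distinct eigenvalues is maximal outside the zero set of a nonzero polynomial in $q$. By \eqref{generic}, one of its monomials dominates the others for large $R$.

Now replace $\zeta$ by $\zeta+\ii s\one$ with $s\in\bR$. This rotates the eigenvalues by $e^{\ii s}$, and it preserves \eqref{generic} for all but countably many $s$. For each such $s$, \eqref{equal} holds for all large integers $R$. So one large integer $R$ serves for uncountably many $s$. For one of these, distinct eigenvalues have distinct real parts. Theorem \ref{criterion} now applies. \qed

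\subsection{Quadrics and Milnor hypersurfaces}

We finish by checking that our argument contains the main theorem of \cite{HK}, and the corresponding theorem of \cite{HKLSo}. Convergence of the big quantum cohomology, which is a hypothesis of Gamma conjecture II, holds in these cases by \cite{Cot20}.

\begin{cor}\label{cor}
Gamma conjecture II holds for smooth quadrics and for Milnor hypersurfaces.
\end{cor}
\begin{proof}
If $u$ is a simple eigenvalue and $E$ is exceptional with $\ch E\in V_u^\phi$, then $[\ch E,\ch E)=1$. So $\cZ(\ch E)$ is, up to sign, the normalized asymptotically exponential section. We also note that the decomposition for $\phi=-\pi/2$ in Theorem \ref{criterion} is obtained from the $\cB_b$ by mutating and grouping.

Let $Y\subset\bP^n\times\bP^m$, $n\ge m$, be a Milnor hypersurface. Choose $\omega$ so that the first wall is given by a line in $\bP^n$. The blocks coming from this wall contain the line bundles of a full exceptional collection of Orlov for the $\bP^{n-1}$-bundle $Y\to\bP^m$, one in each block. By \eqref{generic} and \eqref{reduce}, their values have distinct real parts. So the spectrum is simple, and \eqref{equal} gives the conjecture. The cases $X=Y=\bP^1$ and $X=Y=\bP^1\times\bP^1$ are the same.

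Let $Y$ be a quadric of dimension $n\ge3$. There is a single wall, and $\kappa=0$. The $n$ blocks coming from the wall contain $n$ consecutive line bundles. The small quantum cohomology is semisimple, with exactly $n$ nonzero eigenvalues, all simple \cite{Bea95,HK}. By \eqref{equal}, these blocks have one-dimensional cohomology. So we may replace our decomposition by Kapranov's \cite{Kap88}, in which the last block is generated by the twisted spinor bundles. This settles odd $n$.

For even $n$, the plane $V^\phi_0$ has two orthonormal bases. One comes from the mutated pair of spinor bundles, and the other from the two asymptotically exponential sections. The monodromy reflection in the primitive class exchanges the members of each basis \cite[Theorem 4.1 and Section 6.2.2]{HK}. Such a basis is unique up to order and signs, so the two agree.
\end{proof}

\end{document}
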